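\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1. #2.}}

\title{Sarnak's conjecture for systems of zero entropy dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

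\begin{document}

\begin{abstract}
We prove that the M\"obius function is orthogonal, in ordinary Ces\`aro averages and uniformly in the initial point, to every topological dynamical system whose mean complexity is at most $\exp(n^{o(1)})$. In particular, Sarnak's conjecture holds for all systems of zero upper entropy dimension. We show that a correlation at a single scale produces an approximately multiplicative function, and that every such function is Gowers uniform on almost all intervals of slightly more than polylogarithmic length. The proof uses the recent zero-free half-plane for Dirichlet $L$-functions. With the Vinogradov--Korobov region instead, it covers mean complexity $\exp((\log n)^{\beta})$ for every $\beta<3/2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,T)$ be a topological dynamical system, that is, a continuous self-map $T$ of a compact metric space $(X,d)$. Its \emph{mean complexity} $S_n(\varepsilon)$ is the least number of $\varepsilon$-balls for the metric
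\[
\bar d_n(x,y)=\frac1n\sum_{i=0}^{n-1}d(T^ix,T^iy)
\]
that cover $X$. Covering only a set of measure $1-\varepsilon$ gives the complexity of an invariant measure. The bounded case is well understood. By work of Ferenczi \cite{F97} and Huang et al.\ \cite{HLTXY21}, a measure has bounded complexity exactly when it has discrete spectrum. In \cite{LYZ26}, Li, Yu and Zhong localized this result to a single finite partition.

One of the main reasons for studying these quantities is Sarnak's conjecture \cite{S11}. It asserts that if $(X,T)$ has zero entropy, then the M\"obius function $\mu$ satisfies
\begin{equation}\label{eq:sarnak}
\lim_{N\to\infty}\frac1N\sum_{n\le N}\mu(n)F(T^nx)=0
\qquad\text{for all }F\in C(X),\ x\in X.
\end{equation}
In \cite{HWY19}, Huang, Wang and Ye proved \eqref{eq:sarnak} when every invariant measure has complexity $n^{o(1)}$ along a subsequence. For logarithmic averages, Frantzikinakis and Host \cite{FH18} reached linear word growth, McNamara \cite{M21} reached subquadratic word growth, and Huang, Xu and Ye \cite{HXY20} reached sublinear measure complexity.

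We say that $(X,T)$ has \emph{zero mean entropy dimension} if
\[
\lim_{n\to\infty}n^{-\gamma}\log S_n(\varepsilon)=0\qquad\text{for all }\gamma,\varepsilon>0 .
\]
The Bowen metric dominates $\bar d_n$, so this class contains all systems of zero upper entropy dimension in the sense of \cite{DHP11}. Our main result is the following.

\begin{thm}\label{thm:main1}
If $(X,T)$ has zero mean entropy dimension, then for every $F\in C(X)$,
\[
\lim_{N\to\infty}\ \sup_{x\in X}\Bigl|\frac1N\sum_{n\le N}\mu(n)F(T^nx)\Bigr|=0 .
\]
\end{thm}

The theorem concerns every scale $N$, so we cannot average over scales as one does for the logarithmic conjecture. Instead, from a correlation at one scale we build a new function $f$, out of the orbit itself, which satisfies $f(pn)\approx-f(n)$ on a long stretch of scales. The second theorem applies to such functions. We write $A\lll B$ if $\log A=o(\log B)$. Averages over primes carry the weights $1/p$, and $\E^{\log}$ denotes a logarithmic average.

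\begin{thm}\label{thm:main2}
Let $N\to\infty$. Let $P_1,P_2,D$ and $f\colon\mathbb N\to\mathbb C$ depend on $N$, with $|f|\le1$ and $\log N\lll P_1\lll P_2\lll D\le N$. Suppose that
\begin{equation}\label{eq:mult}
\E_{p\in[P_1,P_2)}\,\E^{\log}_{n\in[ND,ND^2]}\,|f(pn)+f(n)|\to0 .
\end{equation}
Then for every $k\ge1$, the normalized Gowers norms of $f$ satisfy
\[
\E^{\log}_{x\in[ND,ND^2]}\,\|f\|_{U^{k+1}([x,\,x+x/N])}\to0 .
\]
\end{thm}

For the M\"obius and Liouville functions, Matom\"aki et al.\ \cite{MRTTZ23} proved Gowers uniformity on almost all intervals $[x,x+x^\theta]$, extending \cite{MRT20}. For linear phases, see Pilatte \cite{P26} for a shorter unconditional range. Also for linear phases, Walsh \cite{W23} reached the lengths in Theorem~\ref{thm:main2} under the generalized Riemann hypothesis, and he predicted that the same should hold for nilsequences.

Both theorems use the zero-free half-plane of \cite{O26}, stated below as Theorem~\ref{thm:zero}. This is a recent preprint, and it is the only unrefereed input. Without it, the same proof gives Theorem~\ref{thm:main1} whenever $\log S_n(\varepsilon)=O_\varepsilon((\log n)^\beta)$ for some $\beta<3/2$; see Remark~\ref{rem:VK}.

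Several ideas come from earlier work. Relating local phases by Elliott's inequality, lifting them to a large modulus, and following them around cycles all go back to \cite{MRT20}. Lemmas~\ref{lem:two}, \ref{lem:two-nil} and \ref{lem:sieve}(1) are variants of tools in \cite{MRTTZ23}. The importance of relations that fail with very small probability was recognized in \cite{W23}. We obtain such relations by a majority vote in the style of \cite{BLR93}. Dilating a correlation by $p$ and then removing the condition $p\mid m$ is due to Tao \cite{T16,T17}, and low complexity was combined with short-interval uniformity in \cite{MRTTZ23} to count sign patterns. The main new steps are the construction of $f$ from a single scale, a packing argument that makes the set of correlating nilsequences almost equivariant, and the treatment of non-abelian nilmanifolds.

Section 2 collects facts about primes and nilsequences. Section 3 proves a rigidity statement for almost equivariant families of polynomials. Theorem~\ref{thm:main2} is proved in Section 4 and Theorem~\ref{thm:main1} in Section 5.

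\section{Preliminaries on primes and nilsequences}

\subsection{Conventions}
The parameter $N$ tends to infinity along a sequence, and $\cL=\log N$. Every object may depend on $N$ unless it is called \emph{fixed}. Implied constants are fixed. \emph{Almost all} means all but a proportion $o(1)$. We pass to subsequences freely. A statement proved for every sequence of data holds uniformly in the data. A statement proved for each fixed value of a parameter remains true when the parameter varies slowly enough. All selections below can be made measurably.

We write $e(t)=e^{2\pi it}$ and $\E_{n\in I}=|I|^{-1}\sum_{n\in I\cap\Z}$, and $n\sim Y$ means $n\in(Y,2Y]$. Functions on $\mathbb N$ are extended by zero to $\Z$.

\subsection{Averages over primes}

\begin{thm}[\cite{O26}]\label{thm:zero}
No Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.
\end{thm}

Put $Z=\cL$. Let $\delta_\chi$ be $1$ if the Dirichlet character $\chi$ is principal and $0$ otherwise. We use Theorem~\ref{thm:zero} only through the following estimate, in which $\chi$ and $C$ are fixed:
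\begin{equation}\label{eq:pnt}
\sum_{p\le P}\chi(p)p^{it}\log p=\delta_\chi\frac{P^{1+it}}{1+it}+O(P\cL^{-C})
\qquad(Z\lll P\le N,\ |t|\le N^C).
\end{equation}
To obtain it, apply Perron's formula to $-(L'/L)(s-it,\chi)$, truncated at a height of order $\cL^{C+3}$. Then move the contour to $\operatorname{Re}s=15/16$, using $L'/L=O(\cL)$ away from the pole.

The set $\cP$ of primes in $[P_1,P_2)$ is a \emph{block} if $P_2=eP_1$, and a \emph{range} if $P_1\lll P_2$. Up to a proportion $o(1)$, a range is a disjoint union of blocks. We write $A\lll\cP\lll B$ if $A\lll P_1$ and $P_2\lll B$. Let $\sigma$ be the probability measure proportional to $\mathrm dy/y$ on $[\log P_1,\log P_2]$.

\begin{lem}\label{lem:gap}
Let $\cP$ be a block or a range with $Z\lll\cP\lll N$, and let $\chi$ and $C$ be fixed.
\begin{enumerate}
\item For $|t|\le N^C$, we have $\E_{p\in\cP}\chi(p)p^{it}=\delta_\chi\int e^{ity}\dd\sigma(y)+O(\cL^{-C})$.
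\item Let $|h|\le1$ be supported in an interval of length $O(\cL)$ and have total variation $N^{O(1)}$. Then
\[
\Bigl\|\E_{p\in\cP}\chi(p)h(\cdot\pm\log p)-\delta_\chi\int h(\cdot\pm y)\dd\sigma(y)\Bigr\|_{L^2(\R)}=O(\cL^{-C}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eq:pnt} by partial summation. Part (2) follows from (1) with a larger $C$, Plancherel's theorem, and the bound $|\hat h(t)|\le N^{O(1)}/|t|$.
\end{proof}

The next lemma is Elliott's inequality \cite[Lemma 4.7]{E79}, combined with the fact that $\sum_{p\in\cP}1/p\to\infty$ for a range.

\begin{lem}\label{lem:elliott}
If $\cP$ is a range, $I$ is an interval with $\cP\lll|I|$, and $|F|\le1$, then
\[
\E_{p\in\cP}\bigl|\E_{n\in I/p}F(pn)-\E_{n\in I}F(n)\bigr|=o(1).
\]
\end{lem}

\subsection{Polynomials}
Fix $k\ge1$. Let $V$ be the space of real polynomials of degree at most $k$, and let $V_\Z=V\cap\Z[t]$. For a function $\phi$ on $\R$ put $D_r\phi(t)=\phi(rt)$. For $\phi\in V$ and an interval $I$ put
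\[
\Delta\phi(t)=t\frac{\mathrm d\phi}{\mathrm dt},\qquad
\osc_I\phi=\sup_I\phi-\inf_I\phi,\qquad
[\phi]_I=\inf_{\gamma\in V_\Z}\osc_I(\phi-\gamma).
\]
Rescaling $I$ to $[0,1]$ shows two facts. Moving the endpoints of $I$ by $o(|I|)$ changes $\osc_I$ by a factor $1+o(1)$. A nonconstant $\gamma\in V_\Z$ has $\osc_I\gamma\gg|I|$ when $|I|\ge1$.

\begin{lem}\label{lem:two}
Let $p\ne p'$ be primes and $K\ge1$, with $pp'K\lll|I|$. If $[D_p\phi]_{I/p}<K$ and $[D_{p'}\phi]_{I/p'}<K$, then $[\phi]_I<K$.
\end{lem}

\begin{proof}
Choose $\gamma\in D_{1/p}V_\Z$ and $\gamma'\in D_{1/p'}V_\Z$, without constant terms, such that $\phi-\gamma$ and $\phi-\gamma'$ have oscillation less than $K$ on $I$. Then $(pp')^k(\gamma-\gamma')\in V_\Z$ has oscillation $o(|I|)$. So $\gamma=\gamma'$, and hence $\gamma\in V_\Z$.
\end{proof}

\subsection{Nilsequences}
We refer to \cite{GT12a} for background. Let $G$ be a fixed connected, simply connected nilpotent Lie group, with a lattice $\Gamma$ and a rational filtration $(G_j)$ of degree at most $k$. Let $\cG$ be the group of polynomial maps $\R\to G$ adapted to the filtration, and let $\Lambda=\{\gamma\in\cG:\gamma(\Z)\subset\Gamma\}$. By a \emph{horizontal character} we mean a continuous homomorphism $\xi\colon G\to\R$ with $\xi(\Gamma)\subset k!\,\Z$. With this normalization, $\xi\circ\gamma\in V_\Z$ for $\gamma\in\Lambda$.

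Let $|x|$ be the distance from $x$ to the identity in a right-invariant Riemannian metric. Put
\[
\|\epsilon\|_I=\sup_{t\in I}|\epsilon(t)|,\qquad
d_I(g,g')=\inf\{\|\epsilon\|_I:\epsilon\in\cG,\ g\in\epsilon g'\Lambda\}.
\]
Then $d_I$ is a pseudometric on $\cG$, and $d_{I/p}(D_pg,D_pg')\le d_I(g,g')$.

From now on $|I|\to\infty$. We use three notions for elements of $\cG$.
\begin{itemize}
\item $\epsilon$ is \emph{smooth} if $\|\epsilon\|_I=O(1)$. After $I$ is rescaled to $[0,1]$, such maps lie in a fixed compact set.
\item $\gamma$ is \emph{rational} if $\gamma(\Z)$ lies in a fixed lattice commensurable with $\Gamma$. Such maps form a group. For a given lattice, the sequences $(\gamma(n)\Gamma)_{n\in\Z}$ are periodic and finite in number \cite[Appendix A]{GT12a}.
\item $g$ is \emph{irrational} if $[\xi\circ g]_I\to\infty$ for every fixed horizontal character $\xi\ne0$. For a set of maps, we require this to hold uniformly.
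\end{itemize}

\begin{lem}\label{lem:factor}
\begin{enumerate}
\item If $g$ is irrational, then $g(n)\Gamma$ equidistributes in $G/\Gamma$ along every progression in $I$ with $\gg|I|$ terms.
\item If $[\xi\circ g]_I=O(1)$ for a fixed $\xi\ne0$, then $g=\epsilon g'\gamma$, where $\epsilon$ is smooth, $\gamma$ is rational, and $g'\in\cG$ takes values in $\ker\xi$.
\item Along a subsequence, every $g$ equals $\epsilon g'\gamma$, where $\epsilon$ is smooth, $\gamma$ is rational, and $g'$ is an irrational map into a fixed connected rational subgroup.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \cite[Theorem 2.9]{GT12a}. For (2), let $j$ be maximal with $\xi(G_j)\ne0$, and choose a rational $v\in\log G_j$ with $\xi(\exp v)=1$. Write $\xi\circ g=\phi+R$ with $\phi=O(1)$ on $I$ and $R\in V_\Z$. We have $\deg(\xi\circ g)\le j$. If $\deg\phi>j$, then the leading coefficient of $\phi$ is a nonzero integer, which is impossible. So $\epsilon=\exp(\phi v)$ and $\gamma=\exp(Rv)$ lie in $\cG$, and $g'=\epsilon^{-1}g\gamma^{-1}$ is as required. Part (3) follows by iterating (2).
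\end{proof}

\begin{lem}\label{lem:two-nil}
There is a fixed $\rho_0>0$ with the following property. Let $\rho<\rho_0$, and let $p\ne p'$ be primes with $pp'\lll|I|$. If $d_{I/p}(D_pg,D_pg')<\rho$ and $d_{I/p'}(D_{p'}g,D_{p'}g')<\rho$, then $d_I(g,g')<\rho$.
\end{lem}

\begin{proof}
Since $G/\Gamma$ is compact, we can choose $\rho_0$ so that no $x$ with $0<|x|<2\rho_0$ fixes a point of $G/\Gamma$. Write $g=\epsilon g'\gamma=\epsilon'g'\gamma'$, where $\|\epsilon\|_I,\|\epsilon'\|_I<\rho$, $\gamma(p\Z)\subset\Gamma$ and $\gamma'(p'\Z)\subset\Gamma$. For $n\in I\cap pp'\Z$, the element $\epsilon(n)^{-1}\epsilon'(n)$ fixes $g'(n)\Gamma$, so it is trivial. Hence $\epsilon=\epsilon'$ and $\gamma=\gamma'$. The Mal'cev coordinates of $\gamma$ are polynomials that are integral on $p\Z$ and on $p'\Z$. They are therefore integral on $\Z$, because $p\Z$ is dense in $\Z_\ell$ for every prime $\ell\ne p$. Thus $\gamma\in\Lambda$.
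\end{proof}

\begin{lem}\label{lem:sieve}
Suppose that the centre of $G$ is one-dimensional and that all automorphisms of $G$ preserve the filtration.
\begin{enumerate}
\item Fix $\delta,\rho>0$ and a continuous $F$ on $G/\Gamma$ which transforms under the centre by a nontrivial character. Let $|h|\le1$. Then a $\rho$-separated set of irrational maps $g$ with $|\E_{n\in I}h(n)F(g(n)\Gamma)|>\delta$ has $O(1)$ elements.
\item If $G$ is non-abelian, $g$ is irrational, $\epsilon$ is smooth and $g\in\epsilon g\Lambda$, then $\xi\circ\epsilon=0$ for each fixed horizontal character $\xi$ and all large $N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $g,g'$ are irrational and that
\begin{equation}\label{eq:corr}
\bigl|\E_{n\in I}F(g(n)\Gamma)\overline{F(g'(n)\Gamma)}\bigr|\ge\delta^2/2 .
\end{equation}
Apply Lemma~\ref{lem:factor}(3) to $(g,g')$, and let $G'\subset G\times G$ be the resulting subgroup. A proper connected rational subgroup of $G$ lies in the kernel of a nonzero horizontal character. So irrationality forces both projections of $G'$ to be onto.

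Suppose that $G'\cap(G\times\{1\})$ is nontrivial. It is connected and normal in $G\times\{1\}$, so it contains the centre. Split $I\cap\Z$ into progressions on which the smooth factor is nearly constant and the rational factor is constant modulo $\Gamma\times\Gamma$. On each progression we average a function
\[
(x,x')\mapsto F(\epsilon_0x\gamma_0\Gamma)\overline{F(\epsilon_0'x'\gamma_0'\Gamma)}
\]
along an irrational map into $G'$. This function is invariant under a fixed rational lattice of $G'$. Translation by the centre of the first factor shows that it has mean zero. Lemma~\ref{lem:factor}(1) now contradicts \eqref{eq:corr}.

By symmetry, $G'$ is the graph of a rational automorphism $\Phi$. Hence $g'=\epsilon\,\Phi(g)\gamma$ with $\epsilon$ smooth and $\gamma$ rational. This holds along a subsequence of every sequence of such pairs. So $\Phi$ can be taken from a fixed finite set, and the bounds on $\epsilon$ and $\gamma$ are uniform. For a given $g$, the maps $g'$ satisfying \eqref{eq:corr} therefore lie in $O(1)$ balls of radius $O(1)$. A $\rho$-separated set contains $O(1)$ of them. If the set in the statement has $m$ elements, the Cauchy--Schwarz inequality gives $m^2\delta^2\le O(m)+(\frac12+o(1))m^2\delta^2$. Thus $m=O(1)$.

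(2) Rescale $I$ to $[0,1]$ and let $\epsilon_\infty$ be a limit of $\epsilon$. Since $\epsilon(n)$ fixes $g(n)\Gamma$, Lemma~\ref{lem:factor}(1) shows that each $\epsilon_\infty(t)$ acts trivially on $G/\Gamma$. The kernel of the action is discrete and normal, hence central. The centre is one-dimensional, so it lies in $[G,G]$. Thus $\xi\circ\epsilon=o(1)$ on $I$. Since also $\xi\circ\epsilon\in V_\Z$, it vanishes.
\end{proof}

\subsection{Gowers norms}
The inverse theorem \cite{GTZ12} states the following. If $|f|\le1$ and $\|f\|_{U^{k+1}(I)}\gg1$, then $|\E_{n\in I}f(n)F(g(n)\Gamma)|\gg1$ for some $g\in\cG$. Here $G/\Gamma$ belongs to a fixed finite list of filtered nilmanifolds, and $F$ has Lipschitz norm $O(1)$. We also need a standard consequence of the Gowers uniformity of the primes; compare \cite{FHK07,T17}.

\begin{lem}\label{lem:neumann}
For fixed distinct integers $h_1,\dots,h_r$ there is a fixed $k$ with the following property. If $|f_i|\le1$, $|I|\asymp P\to\infty$ and $\|f_1\|_{U^{k+1}(I)}=o(1)$, then uniformly for $P'\le eP$,
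\[
\sum_{p\le P'}\log p\sum_{m:\,m+ph_1\in I}\ \prod_{i=1}^rf_i(m+ph_i)=o(P^2).
\]
\end{lem}

\begin{proof}
Let $W$ be the product of the primes up to $w$, and split $p$ and $m$ into classes modulo $W$. By \cite{GT10,GT12b,GTZ12}, the normalized von Mangoldt function on a reduced class differs from $1$ by a function whose Gowers norms tend to zero as $P\to\infty$ and then $w\to\infty$. By the Cauchy--Schwarz inequality, as in \cite{FHK07}, we may replace it by $1$. For fixed $w$, the remaining sum is $o(P^2)$ by the generalized von Neumann inequality.
\end{proof}

\section{The rigidity of polynomial phases}

In this section and the next, $\cP$ is a range with $Z\lll\cP\lll D\le N$, and
\[
J=[\log(ND),\log(ND^2)],\qquad I_u=[e^u,(1+\eta)e^u],\qquad \cL^{-O(1)}\le N\eta\le1 .
\]
Thus $I_u/p=I_{u-\log p}$. We abbreviate the subscript $I_u$ to $u$. Let $\eta/\cL\le\eta_0=o(\eta)$. A \emph{move} is a pair $s=(p,v)$ with $p\in\cP$ and $|v|\le\eta_0$, and its \emph{length} is $a=\log p+v$. Likewise $s'=(p',v')$ has length $a'$, and so on. In a random move, $v$ is uniform and independent of $p$. If $u$ is uniform in $J$, then so is $u-a$, up to $o(1)$ in total variation.

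For polynomials or finite sets of polynomials, $\approx$ means that their Hausdorff distance for $[\,\cdot\,]_I$ is $O(1)$ on the relevant interval $I$. Applying $D_p$ carries this relation from $I_u$ to $I_{u-a}$.

\begin{prop}\label{prop:rigid}
Let $M$ be fixed, and let $L(u)\subset V$ be sets with at most $M$ elements. Suppose that $D_pL(u)\approx L(u-a)$ for almost all pairs $(u,s)$ with $u\in J$. Then there are fixed $q,C\in\mathbb N$ such that, for almost all $u_0\in J$, there exist $\tau_1,\dots,\tau_M\in[-N^C,N^C]$ with the following property. For almost all $u\in[u_0,u_0+1]$ and every $\phi\in L(u)$, there are $\psi\in q\phi+V_\Z$ and $i\le M$ such that
\[
|\Delta\psi-\tau_i|\le N\cL^C\quad\text{on }I_u .
\]
\end{prop}

\begin{proof}
We work modulo constant polynomials, and write $O(1)$ for a polynomial of bounded oscillation on the relevant interval. Replace $\cP$ by one of its blocks, the primes in $[P,eP)$, for which the hypothesis still holds. Call $(u,s)$ \emph{bad} if the relation in the hypothesis fails. Put
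\[
U_R=\bigcup_{|j|\le R}[u_0+j\log P-2R,\ u_0+j\log P+2R],
\]
so that $U_R\pm a\subset U_{R+1}$. There is $\kappa$ with $1/\cL\le\kappa=o(1)$ such that, for almost all $u_0$, we have $U_{40}\subset J$ and the bad pairs with $u\in U_{40}$ have measure at most $\kappa^2$. Consider such a $u_0$.

Call a set \emph{negligible} if its measure is $O_C(\cL^{-C})$ for every $C$, uniformly in all parameters. A property holds for \emph{nearly every} $u$ if it holds outside a negligible set. A union of $\cL^{O(1)}$ negligible sets is negligible. Let $R<40$ and $0\le h\le1$. Lemma~\ref{lem:gap}(2), applied to $\E_v(h\one_{U_{R+1}})(\cdot+v)$, gives
\begin{equation}\label{eq:sample}
\int_{U_{R+1}}h\le\kappa\quad\Longrightarrow\quad \E_s\,h(u+a)\le3\kappa\ \text{ for nearly every }u\in U_R .
\end{equation}

\step{1}{Correcting the sets}
Apply \eqref{eq:sample} with $h(w)$ equal to the probability that $(w+a',s')$ is bad. For nearly every $u\in U_{38}$, neither $(u+a+a',s')$ nor $(u+a+a',s)$ is bad, with probability at least $1-6\kappa$ over $(s,s')$. In that case
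\[
D_pL(u+a)\approx D_{pp'}L(u+a+a')\approx D_{p'}L(u+a').
\]
Choose a suitable $s$ depending on $u$, and put $L^*(u)=D_pL(u+a)$. Then
\begin{equation}\label{eq:vote}
L^*(u)\approx D_{p'}L(u+a')\quad\text{with probability at least }1-6\kappa\text{ over }s'.
\end{equation}
For all other $u$ put $L^*(u)=\emptyset$. By \eqref{eq:vote}, $L^*(u)\approx L(u)$ for almost all $u\in U_{38}$.

Call $s$ \emph{regular} if the set of $w\in U_{40}$ with $(w,s)$ bad has measure at most $\kappa$. Almost all moves are regular. Let $s$ be regular. By \eqref{eq:sample}, for nearly every $u\in U_{37}$ there is an $s'$ such that $(u+a',s)$ is not bad and the relation in \eqref{eq:vote} holds at both $u$ and $u-a$. Hence
\begin{equation}\label{eq:exact}
D_pL^*(u)\approx L^*(u-a)\quad\text{for nearly every }u\in U_{37}.
\end{equation}

Let $K$ be a fixed large multiple of the constant implied in \eqref{eq:exact}. By Lemma~\ref{lem:two}, for each $w$ all but $M^2$ primes $p$ satisfy
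\begin{equation}\label{eq:inj}
\phi,\phi'\in L^*(w),\quad [D_p(\phi-\phi')]_{w-\log p}<K\quad\Longrightarrow\quad[\phi-\phi']_w<K .
\end{equation}
After discarding a proportion $o(1)$ of the moves, we may assume that for each regular move \eqref{eq:inj} fails on a subset of $U_{37}$ of measure at most $P^{-1/2}$. This set is negligible.

\step{2}{Lifting to a large modulus}
Choose $\lceil\cL^4\rceil$ regular moves $s_i$ with distinct primes $p_i$, and put $Q=\prod p_i\ge\exp(\cL^4)$. For nearly every $u\in U_{36}$ and each $\phi\in L^*(u)$, \eqref{eq:exact} gives $\phi_i\in L^*(u+a_i)$ with $D_{p_i}\phi_i\approx\phi$. By the Chinese remainder theorem we can choose $\tilde\phi\in\phi+V_\Z$ such that
\[
\tilde\phi\in D_{p_i}\phi_i+O(1)+p_iV_\Z\quad\text{for all }i .
\]
Let $s$ be regular. We claim that for nearly every $u\in U_{30}$, whenever $\phi\in L^*(u)$ and $\phi'\in L^*(u-a)$ are matched by \eqref{eq:exact},
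\begin{equation}\label{eq:lift}
D_p\tilde\phi-\tilde\phi'\in O(1)+QV_\Z .
\end{equation}
Indeed, $D_p\phi_i\approx\phi''$ for some $\phi''\in L^*(u+a_i-a)$. Then $D_{p_i}\phi''\approx D_p\phi\approx\phi'\approx D_{p_i}\phi_i'$, so $\phi''\approx\phi_i'$ by \eqref{eq:inj}. Thus $D_p\phi_i-\phi_i'\in O(1)+V_\Z$. Applying $D_{p_i}$ gives $D_p\tilde\phi-\tilde\phi'\in O(1)+p_iV_\Z$. A decomposition in $O(1)+V_\Z$ is unique modulo constants, so \eqref{eq:lift} follows.

\step{3}{Words}
Let $\cP'$ be the set of $p$ such that $(p,v)$ is regular for at least nine tenths of all $v$. It contains almost all of $\cP$. A \emph{word} of length $\ell$ is a product $r=\prod_{j=1}^\ell q_j/q_j'$ with $q_j,q_j'\in\cP'$ and $1\le\ell\le\cL^2$. Its \emph{height} $\prod q_jq_j'$ is at most $\exp(2\cL^3)$. A word is \emph{small} if $|\log r|\le\eta_0$.

Let $r$ be a word with $|\log r|\le2$, and let $|w-\log r|\le\eta_0$. For nearly every $u\in[u_0,u_0+1]$ and each $\phi\in L^*(u)$, there is $\phi'\in L^*(u-w)$ with
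\begin{equation}\label{eq:walk}
D_r\tilde\phi-\tilde\phi'=\epsilon+Q\gamma,\qquad\osc_{u-w}\epsilon=O(\cL^2),
\end{equation}
where $\gamma$ has rational coefficients whose denominators divide a fixed power of the height. To see this, order the factors so that the partial products have logarithms in $[-3,3]$. For each factor, go down by a regular move $(q_j,v_j)$ and then up by a regular move $(q_j',v_j')$. By the definition of $\cP'$, we can arrange that $v_1-v_1'=w-\log r$ and $v_j=v_j'$ for $j>1$. Now compose the $2\ell$ relations \eqref{eq:lift}.

Next, let $\varpi$ be any prime. We claim that the words of length $\ell=\lfloor\cL^2/2\rfloor$ that avoid $\varpi$ have logarithms which are $\zeta$-dense in $[-1,1]$, where $\zeta=\eta_0/10$. Put $c(t)=\E_{p\in\cP'\setminus\{\varpi\}}p^{it}$. By Lemma~\ref{lem:gap}(1), $|c(t)|\le0.99$ for $1\le|t|\le N^3$. For a random word $r$ of this kind and $|w|\le1$,
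\[
\E\Bigl(1-\frac{|\log r-w|}{\zeta}\Bigr)_+
=\frac{\zeta}{2\pi}\int_\R|c(t)|^{2\ell}\cos(tw)\Bigl(\frac{\sin(\zeta t/2)}{\zeta t/2}\Bigr)^2\dd t .
\]
On $[-1,1]$ the integrand is nonnegative and its integral is $\gg1/\ell$. The rest contributes $O(N^3\,0.99^{2\ell}+\zeta^{-2}N^{-3})=o(1/\ell)$. So the expectation is positive, which proves the claim.

In particular, there is a small word $r_0$ with $\log r_0\ge\eta_0/2$. Also, every $p/p'$ with $p,p'\in\cP'\setminus\{\varpi\}$ is a product of small words avoiding $\varpi$: take successive ratios in a fine chain of words from $1$ to $p/p'$.

\step{4}{Cycles}
Let $r\ne1$ be a small word and put $m=M!$. With $w=0$, \eqref{eq:walk} defines a map from $L^*(u)$ to itself. Two of the first $M+1$ iterates of $\phi$ coincide, which gives a relation between $D_r^i\tilde\phi$ and $D_r^j\tilde\phi$ for some $i<j\le M$. Applying powers of $D_r$ and adding, we obtain
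\[
(D_r^m-1)\tilde\phi=\epsilon_r+Q\gamma_r ,
\]
with the same bounds as in \eqref{eq:walk}. The operator $D_r^m-1$ multiplies $t^j$ by $r^{jm}-1$, so it is invertible modulo constants. Hence
\[
\tilde\phi=\psi_r+Q\vartheta_r,\qquad \psi_r=(D_r^m-1)^{-1}\epsilon_r,\qquad\vartheta_r=(D_r^m-1)^{-1}\gamma_r .
\]
The coefficients of $\psi_r$ and the denominators of $\vartheta_r$ are at most $\exp(O(\cL^3))$. Since $Q\ge\exp(\cL^4)$, all words for which this construction is valid at $u$ give the same pair. We denote it by $(\psi,\vartheta)$.

We now bound the denominators of $\vartheta$. Taking $r=r_0$ shows that they divide an integer $B\le\exp(O(\cL^3))$ which does not depend on $u$. Let $q_0$ be a large fixed integer, let $\varpi$ be a prime dividing $B$, and let $\varpi^c$ be the least power of $\varpi$ exceeding $q_0$. Suppose that $r^{k!m}\equiv1\pmod{\varpi^c}$ for all small words $r$ avoiding $\varpi$. By Step 3, $p^{k!m}$ is then constant modulo $\varpi^c$ on $\cP'\setminus\{\varpi\}$. So this set lies in at most $2\,k!\,m$ classes modulo $\varpi^c$. For large $q_0$ this contradicts the Brun--Titchmarsh inequality if $\varpi^c\le\sqrt P$, and the trivial bound otherwise.

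Thus some small word $r_\varpi$ avoids $\varpi$ and satisfies $r_\varpi^{jm}\not\equiv1\pmod{\varpi^c}$ for $1\le j\le k$. There are $O(\cL^3)$ primes $\varpi$, so for nearly every $u$ the construction is valid for $r_0$ and all the $r_\varpi$. Since $\gamma_{r_\varpi}$ is $\varpi$-integral, the $\varpi$-part of each denominator of $\vartheta$ is at most $q_0$. Therefore $q\vartheta\in V_\Z$ and $q\psi\in q\phi+V_\Z$, where $q=q_0!$.

\step{5}{The real part}
Put $y_0=m\log r_0\asymp\eta_0$. The coefficients of $\psi=\psi_{r_0}$ are $N^{O(1)}$, and
\[
\epsilon_{r_0}=\int_0^{y_0}D_{e^y}\Delta\psi\dd y .
\]
Since $y_0=o(\eta)$, each $D_{e^y}$ differs from the identity by $o(1)$ for the norm $\osc_u$. Hence $\osc_u\Delta\psi\ll\cL^2/\eta_0$. So $\Delta\psi=\tau(u,\phi)+O(N\cL^{O(1)})$ on $I_u$, for a constant $\tau(u,\phi)=O(N^{O(1)})$.

Finally, let $|w|\le1$, choose a word $r$ with $|w-\log r|\le\eta_0$, and apply \eqref{eq:walk}. Suppose that $u'=u-w$ also lies in $[u_0,u_0+1]$, and write $\tilde\phi'=\psi_1+Q\vartheta_1$ as above. Then
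\[
D_r\psi-\psi_1-\epsilon=Q(\gamma+\vartheta_1-D_r\vartheta),
\]
and both sides vanish because of the size of $Q$. Apply $\Delta$, which commutes with $D_r$. This gives $\tau(u,\phi)-\tau(u',\phi')=O(N\cL^{O(1)})$. For each $w$ this holds for nearly every such $u$. By Fubini's theorem, a single $u'$ serves for almost all $u$. We take the $\tau_i$ to be the numbers $q\tau(u',\phi')$ with $\phi'\in L^*(u')$. Passing from $L^*(u)$ to $L(u)$ changes $\psi$ by $O(1)$, and hence $\Delta\psi$ by $O(1/\eta)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main2}}

Let $f$ satisfy \eqref{eq:mult}, and keep the notation of Section 3. A \emph{twist} is a fixed function $b(n)=\one_{d\mid n}\,\chi(n/d)$, where $\chi$ is a Dirichlet character. Every periodic function is a linear combination of twists, and $b(pn)=\chi(p)b(n)$ for $p\in\cP$. By \eqref{eq:mult} and Lemma~\ref{lem:elliott}, for almost all $u\in J$ we have, uniformly in $|F|\le1$,
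\begin{equation}\label{eq:down}
\E_{p\in\cP}\bigl|\E_{n\in I_u}f(n)b(n)F(n)+\chi(p)\,\E_{n\in I_{u-\log p}}f(n)b(n)F(pn)\bigr|=o(1).
\end{equation}
We first exclude the phases that Proposition~\ref{prop:rigid} produces.

\begin{lem}\label{lem:major}
Let $b$ be a twist and let $C$ be fixed. For almost all $u_0\in J$,
\[
\sup_{|\tau|\le N^C}\int_{u_0}^{u_0+1}\bigl|\E_{n\in I_u}f(n)b(n)n^{i\tau}\bigr|\dd u=o(1).
\]
\end{lem}

\begin{proof}
For almost all $u_0$, \eqref{eq:down} holds at both $u$ and $u-\log p'$ for almost all $(u,p')\in[u_0,u_0+1]\times\cP$. Put $B(u)=\E_{n\in I_u}f(n)b(n)(ne^{-u})^{i\tau}$. It has total variation $N^{O(1)}$ on $[\cL,4\cL]$. By \eqref{eq:down} and Lemma~\ref{lem:gap}(2), for almost all $(u,p')$,
\begin{equation}\label{eq:B}
B(w)=-\delta_\chi\int B(w-y)\dd\sigma(y)+o(1)\qquad\text{for }w=u\text{ and }w=u-\log p'.
\end{equation}
This settles the case of non-principal $\chi$. Otherwise, fix $\kappa>0$ and restrict $p'$ to the initial part of $\cP$ of mass $\kappa$. Translation by $\log p'$ changes $\sigma$ by $O(\kappa)$ in total variation. So \eqref{eq:B} gives $B(u-\log p')=B(u)+O(\kappa)$. On the other hand, \eqref{eq:down} gives $B(u-\log p')=-B(u)+o(1)$. Thus $B(u)=O(\kappa)$ for almost all $u\in[u_0,u_0+1]$.
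\end{proof}

\begin{prop}\label{prop:nil}
Fix a filtered nilmanifold $G/\Gamma$, a continuous function $F$ on it, and a twist $b$. Put $c_u(g)=\E_{n\in I_u}f(n)b(n)F(g(n)\Gamma)$. For every $\eta$ as in Section 3,
\[
\E_{u\in J}\sup_{g\in\cG}|c_u(g)|=o(1).
\]
\end{prop}

\begin{proof}
We use induction on $\dim G$, for all filtrations at once. The conclusion extends automatically to periodic $b$ and to compact families of $F$. Dimension zero is Lemma~\ref{lem:major}. Suppose that the statement fails for $G$.

\step{1}{Reductions}
By Fej\'er approximation we may assume that $F$ transforms under the centre by a character. If this character is trivial on a connected rational subgroup of positive dimension, we pass to the quotient and use the induction hypothesis. So the centre is one-dimensional and the character is nontrivial. Replace $G_j$ by the $\lceil j/k\rceil$-th term of the lower central series, and increase $k$ accordingly. This enlarges $\cG$, and Lemma~\ref{lem:sieve} now applies.

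Fix $\xi\ne0$ and $K$. The maps $g$ with $[\xi\circ g]_u\le K$ contribute $o(1)$. Indeed, factor $g=\epsilon g'\gamma$ by Lemma~\ref{lem:factor}(2). Replace $\eta$ by a small constant multiple of it, and split into residue classes. Then $F(g(n)\Gamma)$ is close to $F(\epsilon_0\gamma_0\cdot\gamma_0^{-1}g'(n)\gamma_0\Gamma)$ with $\epsilon_0,\gamma_0$ bounded, and the induction hypothesis applies to $\ker\xi$.

Let $\omega\to\infty$ slowly. Let $\Xi$ be a set of at most $\omega$ nonzero horizontal characters which eventually contains each fixed one. For $1\le\theta\le2$ put
\[
\Omega_\theta(u)=\{g\in\cG:\ |c_u(g)|>\theta\delta,\ \ [\xi\circ g]_u>\theta\omega\text{ for all }\xi\in\Xi\}.
\]
For a suitable fixed $\delta>0$, the set $\Omega_2(u)$ is nonempty for a positive proportion of $u\in J$. By Lemma~\ref{lem:sieve}(1), the $1$-separated subsets of $\Omega_1(u)$ have at most $M$ elements, with $M$ fixed. We take $\eta_0=\eta\,\omega^{-1/(2k)}$.

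\step{2}{Equivariance}
We claim that for some $\theta=\theta(N)$, the sets $\Omega(u)=\Omega_\theta(u)$ satisfy, for almost all $(u,s)$,
\begin{equation}\label{eq:equiv}
D_p\Omega(u)\text{ and }\Omega(u-a)\text{ are at Hausdorff distance }o(1)\text{ for }d_{u-a}.
\end{equation}
Fix $0<\rho<\rho_0/2$ and a small $\kappa>0$. Let $n_\theta(u)$ be the largest size of a $\theta\rho$-separated subset of $\Omega_\theta(u)$. It is $O_\rho(1)$ and nonincreasing in $\theta$. So for some $\theta\le2-\kappa$,
\[
\E_{u\in J}\bigl(n_\theta(u)-n_{\theta+\kappa}(u)\bigr)=O_\rho(\kappa).
\]
Let $A(u)$ be a set attaining $n_{\theta+\kappa}(u)$. For almost all $(u,s)$, the set $D_pA(u)$ is a $\theta\rho$-separated subset of $\Omega_\theta(u-a)$. Indeed, the correlations are preserved by \eqref{eq:down}, the bounds on $[\xi\circ g]$ by Lemma~\ref{lem:two}, and the separation by Lemma~\ref{lem:two-nil}. The shift by $v=o(\eta)$ changes each threshold by a factor $1+o(1)$.

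Thus $n_\theta(u-a)\ge n_{\theta+\kappa}(u)$ for almost all $(u,s)$. The integers $n_\theta(u-a)$ and $n_\theta(u)$ have the same mean up to $o(1)$. Therefore
\[
n_\theta(u)=n_{\theta+\kappa}(u)=n_\theta(u-a)
\]
with probability $1-O_\rho(\kappa)$. In that case $A(u)$ and $D_pA(u)$ are maximal $\theta\rho$-separated subsets of $\Omega_\theta(u)$ and $\Omega_\theta(u-a)$, so they are $2\rho$-dense there. Letting $\kappa$ and $\rho$ tend to zero slowly, with $\kappa$ small in terms of $\rho$, proves \eqref{eq:equiv}.

\step{3}{The abelian case}
Here $G/\Gamma=\R/\Z$ and $F$ is a multiple of a character. Let $L(u)$ consist of the polynomials $k!g$, where $g$ runs through a maximal $1$-separated subset of $\Omega(u)$. By \eqref{eq:equiv}, Proposition~\ref{prop:rigid} applies. So for a positive proportion of $u_0$ there is $|\tau|\le N^C$ with the following property. For a set of $u\in[u_0,u_0+1]$ of measure $\gg1$, some $g\in\Omega(u)$ satisfies $q\,k!\,g\in\psi+V_\Z$, where $\psi(t)-\tau\log t$ has derivative $O(N\cL^Ce^{-u})$ on $I_u$.

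On subintervals of relative length $\eta'=\eta\cL^{-C-1}$, the sequence $F(g(n))$ is then, up to $o(1)$, a constant times $n^{i\tau'}$ times one of $O(1)$ periodic functions. Here $\tau'$ is a fixed multiple of $\tau$. This contradicts Lemma~\ref{lem:major} for $\eta'$.

\step{4}{Horizontal phases in the non-abelian case}
Fix a horizontal character $\xi\ne0$ and $\kappa>0$. The set $\Omega(u)$ is covered by $M$ balls of radius $1$. So for each $u$, at most $M^2$ of the numbers $K=100^j$, $j\ge1$, have the property that some distance within $\Omega(u)$ lies in $(K,10K]$. We can therefore fix $K$ so that this happens for a proportion at most $\kappa$ of all $u$. For the other $u$, the condition $d_u\le K$ is an equivalence relation on $\Omega(u)$ with at most $M$ classes.

When $u$ and $u-a$ are both of this kind and \eqref{eq:equiv} holds, $D_p$ induces a surjection from the classes at $u$ onto the classes at $u-a$. Comparing the mean numbers of classes shows that it is a bijection with probability $1-O(M\kappa)$.

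For $g\in\Omega(u)$ put
\[
C(g)=\{\xi\circ(\epsilon g):\ \|\epsilon\|_u\le2K,\ \epsilon g\text{ lies in the class of }g\}\subset V .
\]
This set has diameter $O(K)$ in the supremum norm on $I_u$. By Lemma~\ref{lem:sieve}(2), for smooth $\epsilon$ the coset $\epsilon g\Lambda$ determines $\xi\circ\epsilon$. So $C(g)$ does not change if $2K$ is replaced by a larger constant.

Suppose that the map on classes is a bijection, and let $g'$ lie in the class corresponding to that of $g$. Write $g'=\epsilon_0(D_pg)\gamma$ with $\epsilon_0$ smooth and $\gamma\in\Lambda$. By \eqref{eq:equiv}, the class of $g'$ and the image of the class of $g$ are at Hausdorff distance $o(1)$. Moreover, if $\epsilon,\epsilon'$ are smooth and $\epsilon'g'\in\epsilon_1D_p(\epsilon g)\Lambda$ with $\|\epsilon_1\|_{u-a}=o(1)$, then Lemma~\ref{lem:sieve}(2) gives
\[
\xi\circ(\epsilon'g')=D_p\bigl(\xi\circ(\epsilon g)\bigr)+\xi\circ\gamma+\xi\circ\epsilon_1 .
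\]
So $C(g')$ and $D_pC(g)+\xi\circ\gamma$ are at Hausdorff distance $o(1)$ in the supremum norm.

Let $\phi_g\in V$ be the polynomial whose value at each of $k+1$ equally spaced points of $I_u$ is the supremum of the values of $C(g)$ there. This operation commutes with translations of $V$ and is Lipschitz for the Hausdorff distance. Moving the points by $o(|I_u|)$ changes $\phi_g$ by $o(1)$. Also $\phi_g-\xi\circ g=O(K)$ on $I_u$.

Let $L(u)$ contain one $\phi_g$ for each class, and let it be empty for the excluded $u$. Now let $\kappa\to0$ slowly. We obtain sets with $|L(u)|\le M$, nonempty for a positive proportion of $u$, such that:
\begin{enumerate}
\item[(i)] $[q\phi]_u\ge\omega/2$ for all $\phi\in L(u)$ and each fixed $q\in\mathbb N$;
\item[(ii)] for almost all $(u,s)$, the sets $D_pL(u)+V_\Z$ and $L(u-a)+V_\Z$ are at Hausdorff distance $o(1)$ in the supremum norm on $I_{u-a}$.
\end{enumerate}
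The point of (ii) is that it also controls the constant terms.

\step{5}{The contradiction}
By Proposition~\ref{prop:rigid} there are $u_0$, a number $|\tau|\le N^C$, a set $A\subset[u_0,u_0+1]$ with $|A|\gg1$, and polynomials $\psi_u\in qL(u)+V_\Z$ for $u\in A$, such that $|\Delta\psi_u-\tau|\le N\cL^C$ on $I_u$. We can also arrange that (ii) holds for almost all $(u,s)$ with $u\in A$ and $p$ in some block. Choose such $(u,s)$ at random, and put
\[
y=u-a,\qquad z=(D_p\psi_u)(e^y)=\psi_u(e^{u-v})\bmod1 .
\]
With probability $1-o(1)$, we have $D_p\psi_u\in q\phi+V_\Z+o(1)$ for some $\phi\in L(y)$. Take two outcomes with the same $y$ and the same $\phi$. Their polynomials $D_p\psi_u$ differ by an element of $V_\Z$ plus $o(1)$. The difference has oscillation $\cL^{O(1)}=o(|I_y|)$, so that element is a constant. Hence, with probability $1-o(1)$, $z$ lies within $o(1)$ of a set of at most $M$ points determined by $y$.

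We show that, on the contrary, $z$ is asymptotically uniform given $y$. Fix an integer $j\ne0$ and put
\[
B(w)=\frac1{2\eta_0}\int_{A\cap[w-\eta_0,w+\eta_0]}e\bigl(j\psi_u(e^w)\bigr)\dd u .
\]
This function has Lipschitz constant $N^{O(1)}$. For any $|h|\le1$,
\begin{equation}\label{eq:weyl}
\E\,h(y)e(jz)=\frac1{|A|}\int h(y)\,\E_pB(y+\log p)\dd y .
\end{equation}
By (i), $\psi_u$ has oscillation $\gg(\eta_0/\eta)^k\omega=\sqrt\omega$ on $[e^{u-\eta_0},e^{u+\eta_0}]$. Van der Corput's lemma gives $\E_v\,e(j\psi_u(e^{u-v}))=o(1)$. So the integral of $B$ over any interval is $o(1)$, and hence $\int B(y+w)\dd\sigma(w)=o(1)$ uniformly in $y$. The integrand in \eqref{eq:weyl} is supported in an interval of length $O(1)$, so \eqref{eq:weyl} is $o(1)$ by Lemma~\ref{lem:gap}(2). Thus $\E\,|\E(e(jz)\mid y)|=o(1)$ for every fixed $j\ne0$. By the Erd\H os--Tur\'an inequality, this contradicts the previous paragraph.
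\end{proof}

Proposition~\ref{prop:nil} with $b=1$ and $\eta=1/N$, together with the inverse theorem, proves Theorem~\ref{thm:main2}.

\section{Proof of Theorem~\ref{thm:main1}}

Suppose that Theorem~\ref{thm:main1} fails. After a dyadic decomposition, there are a fixed continuous $F\colon X\to[-1,1]$, a fixed $\delta>0$, a sequence $N\to\infty$, and points $x_N$, such that $\alpha(n)=F(T^nx_N)$ satisfies
\[
|\E_{n\sim N}\mu(n)\alpha(n)|\ge\delta .
\]
A \emph{window} of a sequence is a string of consecutive values. By uniform continuity of $F$, for all $\varepsilon>0$ and $n$ there is a set $\mathcal W_n(\varepsilon)\subset[-1,1]^n$, independent of $N$, such that every window of $\alpha$ of length $n$ is within $\varepsilon$ of $\mathcal W_n(\varepsilon)$ in the mean. For fixed $\varepsilon$ we can take $\log|\mathcal W_n(\varepsilon)|\le n^{o(1)}$.

Take $H=\lfloor\cL^A\rfloor$, where $A\to\infty$ and $\varepsilon\to0$ slowly. Then
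\begin{equation}\label{eq:H}
Z\lll H\lll N,\qquad|\mathcal W_H(\varepsilon)|=N^{o(1)} .
\end{equation}
By concatenating elements of $\mathcal W_H(\varepsilon)$, we obtain $\alpha'\colon\Z\to[-1,1]$, supported on $(N,2N]$, which has $N^{o(1)}$ windows of length $H$ and satisfies $\E_{n\sim N}|\alpha-\alpha'|=o(1)$. Call a function $\Z\to[-1,1]$ \emph{simple} if it has $N^{o(1)}$ windows of length $\lfloor H^{1/2}\rfloor$. Choose three ranges of primes with
\[
Z\lll\cP\lll\cR\lll\cQ\lll H .
\]
Let $Q_1,Q_2$ be the endpoints of $\cQ$, and put $\lambda=\sum_{q\in\cQ}1/q$.

\subsection{An approximately multiplicative function}
Define measures $\nu_Y$ on $\mathbb N$ by
\[
\int h\dd\nu_Y=\E_{q\in\cQ}\,\E_{m\sim Y/q}\,h(m).
\]
Put $\nu=\nu_N$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\nu)$. By the prime number theorem,
\[
\nu_Y(m)=\frac{1+o(1)}{\lambda m\log(Y/m)}\qquad\text{for }Q_1\le Y/m\le Q_2/2 .
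\]
Hence $\nu_Y-\nu$ has total variation $o(1)$ for $N/Q_1\le Y\le NQ_1$. Together with Lemma~\ref{lem:elliott}, this gives
\begin{equation}\label{eq:inv}
\E_p\int h(pm)\dd\nu(m)=\int h\dd\nu+o(1)\qquad(|h|\le1).
\end{equation}
Throughout this subsection, $\E_p$ may be taken over either $\cP$ or $\cR$.

\begin{lem}\label{lem:beta}
There is a convex combination $\beta$ of simple functions such that
\[
\E_{q\in\cQ}\,\E_{m\sim N/q}\,\beta(m)\alpha'(qm)\ge\delta^2-o(1),\qquad
\E_p\int|\beta(pm)+\beta(m)|\dd\nu(m)=o(1).
\]
\end{lem}

\begin{proof}
Let $\beta_0(m)$ be the unweighted mean of $\alpha'(qm)$ over the $q\in\cQ$ with $qm\sim N$, or $0$ if there are none. The first average in the statement equals $\langle\beta,\beta_0\rangle$. Since $\mu(qm)=-\mu(m)$ unless $q\mid m$, Lemma~\ref{lem:elliott} gives $|\langle\mu,\beta_0\rangle|\ge\delta-o(1)$.

Let $\kappa\to0$ slowly, and define
\[
\mathcal Ah(m)=-\tfrac12\bigl(\E_{p\in\cP}+\E_{p\in\cR}\bigr)h(pm),\qquad
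\beta=\kappa\sum_{0\le j<\kappa^{-2}}(1-\kappa)^j\mathcal A^j\beta_0 .
\]
By \eqref{eq:inv}, for $|h|\le1$ we have $\langle\mu,\mathcal Ah\rangle=\langle\mu,h\rangle+o(\kappa^2)$ and $\|\mathcal Ah\|\le\|h\|+o(\kappa^2)$. So $|\langle\mu,\beta\rangle|\ge\delta-o(1)$, and hence $\|\beta\|\ge\delta-o(1)$. Moreover, uniformly,
\[
\beta-(1-\kappa)\mathcal A\beta=\kappa\beta_0+o(\kappa).
\]
Taking the inner product with $\beta$ gives $\langle\beta,\beta_0\rangle\ge\|\beta\|^2-o(1)$, which is the first assertion. The same identity gives $\beta-\mathcal A\beta=O(\kappa)$. So by \eqref{eq:inv},
\[
\tfrac12\bigl(\E_{p\in\cP}+\E_{p\in\cR}\bigr)\|D_p\beta+\beta\|^2=2\|\beta\|^2-2\langle\mathcal A\beta,\beta\rangle+o(1)=o(1),
\]
which gives the second assertion.

The set of $q\in\cQ$ with $qm\sim N$ is constant on each of $O(Q_2)$ intervals of $m$. Choose one such $q$ at random on each interval. This writes $\beta$ as a convex combination of functions which, on each of $O(Q_2)$ intervals, are zero or have the form $\pm\alpha'(cqm)$. Here $c$ is a product of at most $\kappa^{-2}$ primes from $\cP\cup\cR$, so $cq\lll H$. A window of length $\lfloor H^{1/2}\rfloor$ inside one interval is determined by that interval and by a window of $\alpha'$ of length $H$. There are $O(Q_2H)$ other windows. So these functions are simple.
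\end{proof}

Put
\[
U(n)=\frac1\lambda\sum_{q\in\cQ,\ q\mid n}\beta(n/q),\qquad
W(n)=\frac1\lambda\sum_{q\in\cQ,\ q\mid n}1,\qquad
f=\frac{U}{\max(1,W)} .
\]
Then $|U|\le W$, $|f|\le1$ and $|f-U|\le|W-1|$. On intervals of length at least $N$, every fixed moment of $W$ is $O(1)$, and $W-1$ has mean square $o(1)$. Also $W(pn)=W(n)$ for primes $p\notin\cQ$. Lemma~\ref{lem:beta} and the estimate for $\nu_Y-\nu$ therefore give
\begin{gather}
\E_{n\sim N}f(n)\alpha(n)\ge\delta^2-o(1),\label{eq:fa}\\
\E_p\,\E_{n\sim Y}|f(pn)+f(n)|=o(1)\qquad\text{uniformly for }N\le Y\le NQ_1 .\label{eq:fm}
\end{gather}
The M\"obius function plays no further role.

\subsection{The correlations of \texorpdfstring{$f$}{f}}
The next lemma is where the complexity bound at the scale $H$ is used.

\begin{lem}\label{lem:transfer}
For any fixed integers $h_1,\dots,h_r$,
\[
\E_{p\in\cR}\,\E_{m\sim pN}\,(p\one_{p\mid m}-1)\prod_{i=1}^rf(m+ph_i)=o(1).
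\]
\end{lem}

\begin{proof}
By H\"older's inequality and the properties of $W$, we may replace $f$ by $U$. Expand the product as a sum over $q_1,\dots,q_r\in\cQ$. A term with $q_i=q_j$ and $h_i\ne h_j$ vanishes. The terms with $q_i=q_j$ and $h_i=h_j$ for some $i\ne j$ contribute $O(1/\lambda)$. The rest is a combination, with nonnegative weights of total mass at most $1$, of the functions
\[
\Phi_p(m)=\prod_{i=1}^rq_i\one_{q_i\mid m+ph_i}\,\beta_i\Bigl(\frac{m+ph_i}{q_i}\Bigr),
\]
where the $q_i$ are distinct and the $\beta_i$ are simple. The weights do not depend on $p$. So it suffices to treat one choice of $(q_i,\beta_i)$ and one block of $\cR$. Let the block consist of $n_0$ primes in $[P,eP)$, and put $q_*=\prod q_i$.

Substitute $m=x+j$ and average over $1\le j\le H^{1/3}$. Up to $o(1)$, the quantity to be estimated becomes
\begin{equation}\label{eq:block}
\E_{1\le x\le6PN}\ \frac1{n_0}\sum_pc_p\one_{x\sim pN}\,\E_j\,(p\one_{p\mid x+j}-1)\Phi_p(x+j),\qquad c_p=O(1).
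\end{equation}
Define the \emph{name} of $x$ to consist of $x\bmod q_*$, the set of $p$ in the block with $x\sim pN$, and for each $i$ the window of $\beta_i$ of length $\lfloor H^{1/2}\rfloor$ centred at $\lfloor x/q_i\rfloor$. There are $N^{o(1)}$ names. The name determines $\Phi_p(x+j)$ for all $p$ and $j$.

So the summand indexed by $p$ in \eqref{eq:block} equals $\Psi_p(x)$, where $\Psi_p$ is a function on $\Z/p\Z$ of mean zero that depends only on the name. Moreover $\Psi_p=O(1)$. This is because $j\mapsto\Phi_p(x+j)$ is bounded by $q_*$ and supported on one class modulo $q_*$, while $p\nmid q_*$ and $pq_*\le H^{1/3}$.

Consider the functions $\Psi_p$ belonging to one name, and let $x$ run over all of $[1,6PN]$. Put $\ell=\lfloor\cL/(4\log P)\rfloor$. In the expansion of the $2\ell$-th moment, a product in which some prime occurs exactly once has mean zero over its period. Hence, for a fixed $C$,
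\[
\E_x\Bigl(\frac1{n_0}\sum_p\Psi_p(x)\Bigr)^{2\ell}
\le\Bigl(\frac{C\ell}{n_0}\Bigr)^\ell+\frac{(CP)^{2\ell}}N=N^{-1/4+o(1)},
\]
since $\ell\le\cL=P^{o(1)}$ and $P=N^{o(1)}$. For each fixed $\kappa>0$, the inner average therefore exceeds $\kappa$ in absolute value for a proportion at most $N^{-1/4+o(1)}$ of all $x$. A union bound over the names shows that \eqref{eq:block} is $o(1)$.
\end{proof}

\begin{prop}\label{prop:chowla}
If $h_1,\dots,h_r$ are fixed integers and $h_1\ne h_i$ for all $i>1$, then
\[
\E_{n\sim N}\prod_{i=1}^rf(n+h_i)=o(1).
\]
\end{prop}

\begin{proof}
By \eqref{eq:fm} with $Y=N$, and then by Lemma~\ref{lem:transfer}, the average equals
\[
(-1)^r\,\E_{p\in\cR}\E_{n\sim N}\prod_if(pn+ph_i)+o(1)
=(-1)^r\,\E_{p\in\cR}\E_{m\sim pN}\prod_if(m+ph_i)+o(1).
\]
By \eqref{eq:fm} for $\cP$, Theorem~\ref{thm:main2} applies for every $D$ between the endpoints of $\cR$. Take $\eta=1/N$. Then for each fixed $k$, almost all blocks $[P,eP)$ of $\cR$ satisfy
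\[
\int_{\log(NP)}^{\log(NP)+2}\|f\|_{U^{k+1}(I_u)}\dd u=o(1),
\]
and here $|I_u|\asymp P$. For such a block, write the sum over $m$ as $1/\log(1+\eta)$ times the integral over $u$ of the sum restricted to $m+ph_1\in I_u$. Up to a negligible error, the condition $m\sim pN$ becomes $e^u\in(pN,2pN]$, which confines $p$ to an interval. Group the factors with equal $h_i$. Lemma~\ref{lem:neumann} and partial summation show that the average over the block is $o(1)$.
\end{proof}

\subsection{Conclusion}
We finish with the classical moment argument that derives Sarnak's conjecture from Chowla's \cite{S11,T17}. Fix a small $\varepsilon>0$ and a large integer $n_1$, and put $\ell=\lfloor\varepsilon^2n_1/e^2\rfloor$. By Proposition~\ref{prop:chowla}, for each $w\in\mathcal W_{n_1}(\varepsilon)$,
\[
\E_{n\sim N}\Bigl(\frac1{n_1}\sum_{h=1}^{n_1}f(n+h)w(h)\Bigr)^{2\ell}
\le\binom{n_1}{\ell}\Bigl(\frac{\ell}{n_1}\Bigr)^{2\ell}+o(1)
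\le\Bigl(\frac{e\ell}{n_1}\Bigr)^\ell+o(1).
\]
So the inner average exceeds $\varepsilon$ in absolute value for a proportion at most $e^{-\ell}+o(1)$ of all $n\sim N$. For large $n_1$ we have $|\mathcal W_{n_1}(\varepsilon)|\le\varepsilon e^\ell$. A union bound then gives
\[
|\E_{n\sim N}f(n)\alpha(n)|\le3\varepsilon+o(1).
\]
For $\varepsilon<\delta^2/3$ this contradicts \eqref{eq:fa}, and Theorem~\ref{thm:main1} is proved. \qed

\begin{exam}
Theorem~\ref{thm:main1} applies to every subshift with at most $\exp(n^{o(1)})$ words of length $n$. It also applies to every Lipschitz self-map $T$ of a compact Riemannian manifold with $\operatorname{Lip}(T^n)\le\exp(n^{o(1)})$. Indeed, a net of mesh $\varepsilon/\max_{0\le i<n}\operatorname{Lip}(T^i)$ is $\varepsilon$-dense for $\bar d_n$. No assumption on invariant measures or spectrum is needed in either case.
\end{exam}

\begin{rem}\label{rem:VK}
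The proofs use only that $Z\ge\cL$ and that \eqref{eq:pnt} and \eqref{eq:H} hold. For fixed $\chi$ and any fixed small $c>0$, the Vinogradov--Korobov zero-free region gives \eqref{eq:pnt} with $Z=\exp(\cL^{2/3+c})$. So, independently of Theorem~\ref{thm:zero}, Theorem~\ref{thm:main2} holds when $\exp(\cL^{2/3+c})\lll P_1$. If $\log S_n(\varepsilon)=O_\varepsilon((\log n)^\beta)$ with $\beta<3/2$, then $H=\lfloor\exp(\cL^{2/3+2c})\rfloor$ satisfies \eqref{eq:H} for small $c$. This gives Theorem~\ref{thm:main1} for such systems.
\end{rem}

\begin{rem}
We do not prove Sarnak's conjecture for all systems of zero entropy. The union bound in Lemma~\ref{lem:transfer} requires the logarithm of the complexity at scale $H$ to be $O(\log N)$, while the three ranges of primes must fit between $\log N$ and $H$. These two requirements are incompatible for complexity $\exp(n^\gamma)$ with a fixed $\gamma>0$.
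\end{rem}

\end{document}
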